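\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{conjecture}{Conjecture}[section]
\newtheorem{theoremABC}{Theorem}
\renewcommand{\thetheoremABC}{\Alph{theoremABC}}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\ue}{\mathrm{e}}
\newcommand{\rf}{\mathrm{f}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
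\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\sN}{\mathscr{N}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title[Small fundamental solutions to the Pell equation]
{An asymptotic count of fundamental solutions to the Pell equation below $D^{13/12}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We obtain an asymptotic formula for the number of $D\le x$ such that the fundamental solution of $t^2-Du^2=1$ is at most $D^{\frac12+\alpha}$, for every $\alpha\in[\frac12,\frac7{12}[$, and we improve the known lower bounds on the rest of $[\frac12,1]$. For $\alpha>\frac12$ the constant exceeds the one conjectured by Hooley. The main tool is an optimal spacing estimate for certain points on a three-dimensional torus, which is proved by combining decoupling for the cone with the polynomial method over a finite field.
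\end{abstract}

\maketitle

\section{Introduction and main results}

For a positive integer $D$ that is not a square, consider the Pell equation
\begin{equation}\label{eq:Pell}
t^2-Du^2=1.
\end{equation}
Its solutions $\eta_D=t+u\sqrt D$ with $t,u\ge1$ are the positive powers of the smallest one, the fundamental solution $\varepsilon_D>2\sqrt D$. To measure how often $\varepsilon_D$ is small, one studies
\begin{align*}
S(x,\alpha)&:=|\{(\eta_D,D):D\le x,\ D\ne\square,\ 1<\eta_D\le D^{\frac12+\alpha}\}|,\\
S^\rf(x,\alpha)&:=|\{D\le x: D\ne\square,\ \varepsilon_D\le D^{\frac12+\alpha}\}|.
\end{align*}
The range $\alpha\le\frac12$ was settled by Hooley \cite{Ho84}.

\begin{theoremABC}[Hooley]\label{thm:Hooley}
For fixed $\alpha\in\,]0,\frac12]$ and $x\to+\infty$,
\[
S(x,\alpha)=S^\rf(x,\alpha)=\Big(\frac{4\alpha^2}{\pi^2}+o(1)\Big)\sqrt x\log^2x.
\]
\end{theoremABC}

He also predicted a formula for each larger $\alpha$. We quote the part that concerns us.

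\begin{conjecture}[Hooley]\label{conj}
For $\alpha\in\,]\frac12,1]$, one has $S^\rf(x,\alpha)\sim\pi^{-2}(4\alpha-1)\sqrt x\log^2x$.
\end{conjecture}

Progress on this has taken the form of lower bounds, beginning with Fouvry \cite{Fo16}.

\begin{theoremABC}[Fouvry]\label{thm:Fouvry}
Uniformly for $\alpha\in[\frac12,1]$,
\[
S^\rf(x,\alpha)\ge\frac1{\pi^2}\Big\{4\alpha-1-4\Big(\alpha-\frac12\Big)^2-o(1)\Big\}\sqrt x\log^2x.
\]
\end{theoremABC}

Fouvry removed the negative quadratic term for $\alpha$ near $\frac12$ under a hypothesis on short exponential sums. Bourgain \cite{Bo15} reduced it unconditionally to $O((\alpha-\frac12)^{2+c})$ with some $c>0$. Xi \cite{Xi18} applied the $q$-analogue of van der Corput's method to smooth moduli and added an explicit positive term, smaller than $10^{-3}$, throughout $]\frac12,1]$. For upper bounds, which lose a power of $x$, see Reuss \cite{Re12} and Diao \cite{Di26}.

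Our first result is an asymptotic formula beyond Hooley's range. Put
\begin{equation}\label{eq:kappa}
\kappa:=\frac76\prod_{p\ge3}\Big(1+\frac1{(p+1)^2}\Big)\approx1.33.
\end{equation}

\begin{theorem}\label{thm:main}
For fixed $\alpha\in[\frac12,\frac7{12}[$ and $x\to+\infty$,
\begin{align*}
S^\rf(x,\alpha)&=\frac1{\pi^2}\Big\{4\alpha-1+(\kappa-1)\Big(\alpha-\frac12\Big)^2+o(1)\Big\}\sqrt x\log^2x,\\
S(x,\alpha)&=\frac1{\pi^2}\Big\{4\alpha-1+\kappa\Big(\alpha-\frac12\Big)^2+o(1)\Big\}\sqrt x\log^2x.
\end{align*}
\end{theorem}

On the whole interval we have the following lower bounds.

\begin{theorem}\label{thm:lower}
As $x\to+\infty$, uniformly for $\alpha\in[\frac12,1]$,
\begin{align*}
S^\rf(x,\alpha)&\ge\frac1{\pi^2}\Big\{4\alpha-1+(\kappa-1)\Big(\alpha-\frac12\Big)^2-\Delta(\alpha)-o(1)\Big\}\sqrt x\log^2x,\\
S(x,\alpha)&\ge\frac1{\pi^2}\Big\{4\alpha-1+\kappa\Big(\alpha-\frac12\Big)^2-\Delta(\alpha)-o(1)\Big\}\sqrt x\log^2x,
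\end{align*}
where
\[
\Delta(\alpha)=\begin{cases}
0,&\alpha\in[\frac12,\frac7{12}],\\[1mm]
4(\alpha-\frac12)^2-\frac1{36},&\alpha\in\,]\frac7{12},\frac34],\\[1mm]
\frac43\alpha^2-\frac{19}{36},&\alpha\in\,]\frac34,1].
\end{cases}
\]
\end{theorem}

At $\alpha=1$ the constant for $S^\rf$ exceeds $2.27/\pi^2$, whereas the earlier constants are below $2.001/\pi^2$. Since $\kappa>1$, we also obtain

\begin{corollary}
Conjecture $\ref{conj}$ is false for every $\alpha\in\,]\frac12,\frac7{12}]$.
\end{corollary}

The excess comes from those $\varepsilon_D$ that are squares of units of an order larger than $\bZ[\sqrt D]$, such as $\varepsilon_{12}=(2+\sqrt3)^2$.

\begin{remark}
The additional term in \cite[Theorem 1.1]{Xi18}, as printed in the arXiv version, has a positive derivative at $\alpha=\frac12$. For $\alpha$ very close to $\frac12$ this is incompatible with Theorem \ref{thm:main}, and also with Conjecture \ref{conj}. The discrepancy arises in the evaluation of $B'(x,\alpha)$ in \cite[Section 3.3]{Xi18}, where the sum over $u_2$ omits the constraints $u_1<u_2\le x^\alpha/u_1$. When they are restored, the term is at most $4(\alpha-\frac12)^2$. The pairs gained there satisfy $u_1u_2\le x^{7/12}$, so all of them are accounted for in Theorem \ref{thm:lower}.
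\end{remark}

As in \cite{Fo16,Xi18}, the problem reduces to sums of $\ue(h\overline n^2/m^2)$. We estimate these in Theorem \ref{thm:expsum}, with no assumption on the factorization of $m$. The plan is modelled on that of Bombieri and Iwaniec \cite{BI86}. Stopping the Euclidean algorithm for $(m,n)$ part of the way turns the sum into a sum of values of a trigonometric polynomial at certain points of a three-dimensional torus. One then needs a moment of the polynomial and a spacing estimate for the points. The moment is obtained from decoupling \cite{BD15}, a tool that Bourgain \cite{Bo17} brought to the Bombieri--Iwaniec method. The spacing estimate, Theorem \ref{thm:spacing}, is the heart of the paper. Its proof is a descent that alternates two steps. One passes to sublattices of prime index and uses the polynomial method for tangencies of Ellenberg, Solymosi and Zahl \cite{ESZ16,Za18}. The other uses $\mathrm{SL}_2(\bZ)$ and a decomposition of frequencies of the kind used for restricted projections \cite{GGG22}.

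We do not obtain the asymptotic formula for $\frac7{12}\le\alpha\le1$. The exponents in both the moment and the spacing estimate are best possible, so that range appears to need a different idea.

\subsection*{Notation and convention}
We write $\ue(y)=\ue^{2\pi iy}$ and $\cL=\log x$. The distance from $y$ to $\bZ$ is $\|y\|$, the divisor function is $\tau$, and $n\sim N$ means $N<n\le2N$. The letter $p$ denotes a prime, and $\varepsilon$ an arbitrarily small positive number on which implied constants may depend. We use $|\cdot|$ for the Euclidean norm of a vector, a matrix or the coefficients of a form, and for the cardinality of a finite set.

\section{Fundamental transformations}

We start from the classical factorization of $t^2-1$; compare \cite[Lemma 4.1]{Fo16}.

\begin{lemma}\label{lm:param}
The triples $(t,u,D)$ of positive integers satisfying \eqref{eq:Pell} and $u\ge3$ correspond bijectively to the solutions of
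\begin{equation}\label{eq:abmn}
am^2-bn^2=c,\qquad c\in\{\pm1,\pm2\},\quad a,b\ge1,\quad1\le m<n,\quad(mn,c)=1,
\end{equation}
through $D=ab$, $u=2mn/|c|$ and $t=(am^2+bn^2)/|c|$.
\end{lemma}

\begin{proof}
If $u$ is odd, there is a unique factorization $u=mn$ with $m^2\mid t+1$ and $n^2\mid t-1$, which gives $c=2$. If $u$ is even, then $t$ is odd, and there is a unique factorization $u/2=mn$ with $m^2\mid\frac{t+1}2$ and $n^2\mid\frac{t-1}2$, which gives $c=1$. In both cases $(m,n)=1$, so $m=n$ only when $u\le2$. If $m>n$, exchange the two terms and change the sign of $c$. The stated formulae invert this construction.
\end{proof}

For given $c,m,n$, equation \eqref{eq:abmn} amounts to $bn^2\equiv-c\pmod{m^2}$. From $Dm^2=(bn)^2+cb$ we get $|\sqrt D-bn/m|\le1$. Moreover $2u\sqrt D<\eta_D<3u\sqrt D$. Let $\sN(X_0,X,U)$ count the solutions of \eqref{eq:abmn} with
\[
X_0<bn/m\le X,\qquad mn\le U.
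\]
The triples with $u\le2$ and $D\le x$ number $O(\sqrt x)$. Hence, for $\alpha\le1$ and large $x$,
\begin{equation}\label{eq:sandwich}
\sN(\sqrt x/\cL,\sqrt x-1,x^\alpha\cL^{-3})\le S(x,\alpha)\le\sN(0,\sqrt x+1,x^\alpha)+O(\sqrt x).
\end{equation}

Until the end of Section \ref{sec:count}, $\alpha\in\,]\frac12,1]$ is fixed and $(X_0,X,U)$ is either of the two triples in \eqref{eq:sandwich}. With $B_0=\cL^{100}$, we write
\[
\sN(X_0,X,U)=\sN_1+\sN_2
\]
according as $n>mX/B_0$ or $n\le mX/B_0$. Finally, since $\varepsilon_D^3>D^{3/2}$, the only solutions to be considered are $\varepsilon_D$ and $\varepsilon_D^2$. Thus Theorem \ref{thm:Hooley} gives
\begin{equation}\label{eq:S-Sf}
S(x,\alpha)-S^\rf(x,\alpha)=S^\rf\Big(x,\frac\alpha2-\frac14\Big)\sim\frac1{\pi^2}\Big(\alpha-\frac12\Big)^2\sqrt x\cL^2.
\end{equation}

\section{Evaluation of $\sN_1$ and $\sN_2$}\label{sec:count}

Let $\varrho(y,m)$ be the number of invertible classes $z$ modulo $m^2$ with $z^2\equiv y$. If $(m,c)=1$, the congruence $bn^2\equiv-c\pmod{m^2}$ has $\varrho(-cb,m)\ll m^\varepsilon$ roots $n$. The mean values of $\varrho$ that we need are in Appendix \ref{app:mean}.

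\subsection{The contribution of small $b$}

\begin{lemma}\label{lm:N1}
We have $\sN_1\sim\kappa\pi^{-2}(\alpha-\frac12)^2\sqrt x\cL^2$.
\end{lemma}

\begin{proof}
Put $M_0=\sqrt{U/X}$, so that $\log M_0\sim\frac12(\alpha-\frac12)\cL$. In $\sN_1$ we have $b<B_0$, $m\le M_0\sqrt{B_0}$ and
\[
m\max\{X/B_0,X_0/b\}<n\le\min\{mX/b,U/m\}.
\]
If this interval has length $l$, the number of admissible $n$ is $\varrho(-cb,m)(l/(|c|m^2)+O(1))$. The error terms add up to $O(x^{\frac14+\varepsilon})$. By \eqref{eq:nonsquare}, the terms with $-cb\ne\square$ contribute $O(\sqrt x\cL\log^2B_0)$.

In the remaining terms $c\in\{-1,-2\}$ and $b=|c|f^2$. By \eqref{eq:square}, a fixed $f$ contributes
\[
\Big(\frac4{\pi^2}+o(1)\Big)\frac{\psi(|c|f)}{c^2f^2}\sqrt x\log^2M_0,
\]
and the contribution is $O(\sqrt x\cL^2/f^2)$ uniformly in $f$. We may therefore sum over $f$, and
\[
\sum_{f\ge1}\frac{\psi(f)+\frac14\psi(2f)}{f^2}
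=\Big(\frac{13}{12}+\frac1{12}\Big)\prod_{p\ge3}\Big(1+\frac{p-1}{p+1}\cdot\frac1{p^2-1}\Big)=\kappa.\qedhere
\]
\end{proof}

\subsection{Reduction to exponential sums}
A star on a sum over $m,n$ indicates the conditions $(m,n)=(mn,c)=1$. The following estimate is proved in Section \ref{sec:expsum}.

\begin{theorem}\label{thm:expsum}
Suppose that $1\le N/M\le H\le(MN)^{1/7}$, and let $W$ be a smooth function supported in $[\frac12,3]^2$. Then
\[
\sum_{h\le H}\Big|\sideset{}{^*}\sum_{m,n}W\Big(\frac mM,\frac nN\Big)\ue\Big(\frac{h\overline n^2}{m^2}\Big)\Big|\ll\|W\|_{C^7}(HMN)^{\frac78+\varepsilon}.
\]
\end{theorem}

We use it to count solutions in short boxes. Let $\cI=\,]M,M+M/\cL]$ and $\cJ=\,]N,N+N/\cL]$, where $\frac12\le M\le N$ and $MN\le x$.

\begin{lemma}\label{lm:box}
Fix a small $\eta>0$. Suppose that $B,N\ge\cL^{90}$ and $B\ll\sqrt xM/N$, and that one of the following holds:
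\[
\text{\rm(i) }M\le x^{\frac14-\eta},\qquad\text{\rm(ii) }N\ge M^2x^\eta,\qquad\text{\rm(iii) }MN\le x^{\frac7{12}-10\eta}.
\]
Then
\[
\sideset{}{^*}\sum_{m\in\cI,\,n\in\cJ}\ \sum_{\substack{b\le B\\ m^2\mid bn^2+c}}1=\sideset{}{^*}\sum_{m\in\cI,\,n\in\cJ}\frac B{m^2}+O(\sqrt x\cL^{-3}).
\]
\end{lemma}

\begin{proof}
Case (i) is Fouvry's range \cite{Fo16}, and case (ii) is elementary (compare \cite{FJ12}). Fix $m$, and let $N_c$ be the number of $n\in\cJ$ coprime to $c$. We claim that the number of pairs $(b,n)$ is
\begin{equation}\label{eq:fixedm}
\frac{N_c}{m^2}\sum_{b\le B}\varrho(-cb,m)+O\big(m^\varepsilon\min\{B,\,m+Bm^{-2}\}\big).
\end{equation}
The first bound for the error follows by counting $n$ for each $b$. For the second, complete both variables modulo $m^2$. This leads to
\[
K(r,h)=\sum_{\substack{y\ (\mathrm{mod}\ m^2)\\(y,m)=1}}\ue\Big(\frac{ry+h\overline y^2}{m^2}\Big),
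\]
and the terms with $r=0$ give the main term. Summing over $y$ in each class modulo $m$ leaves only the classes with $ry^3\equiv2h\pmod m$. Hence $K(r,h)\ll m^{1+\varepsilon}(r,m)$, and the terms with $r,h\ne0$ contribute $O(m^{1+\varepsilon})$. The Ramanujan sums $K(r,0)\ll(r,m^2)$ with $r\neq0$ contribute $O(Bm^{\varepsilon-2})$. This proves \eqref{eq:fixedm}.

Now sum over $m$, using Lemma \ref{lm:average} and partial summation. The number of $n\in\cJ$ coprime to $cm$ is $N_c\varphi(m)/m+O(\tau(m))$. We thus get the required main term with an error
\[
\ll M^{1+\varepsilon}\min\{B,M\}+\sqrt xN^{-\frac12}+\sqrt xB^{-\frac14}\cL^5,
\]
which suffices in cases (i) and (ii).

Suppose that (iii) holds and (i) does not. Take $H=(MN)^{1/7}x^{-\eta}$. Since $(MN)^{6/7}\le x^{\frac12-8\eta}$, we have
\[
N/M\le MNx^{-\frac12+2\eta}\le H,\qquad MN/H\le x^{\frac12-7\eta}.
\]
The inner sum in the lemma counts the integers $k$ with $0<k-c\overline n^2/m^2\le B/m^2$. We bound the whole sum from above and from below by replacing $B/m^2$ with a constant $\beta=(1+O(\cL^{-1}))B/M^2$, and the box with a weight $W\ge0$ smoothed at the scale $\cL^{-2}$. As $\beta MN\ll\sqrt x$, this changes the main term by $O(\sqrt x\cL^{-3})$. Then we use Selberg's majorant and minorant of degree $[H/2]$; see \cite[Chapter 1]{Mo94}. Their constant terms are $\beta+O(1/H)$ and their other coefficients are $O(\beta+1/H)$. By Theorem \ref{thm:expsum}, the resulting error is
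\[
\ll MN/H+(\beta+1/H)(HMN)^{\frac78+\varepsilon}\cL^{14}\ll x^{\frac12-\frac\eta2}.\qedhere
\]
\end{proof}

\subsection{Concluding Theorems \ref{thm:main} and \ref{thm:lower}}
The pairs with $n\le2\cL^{90}$ contribute $\ll\sum(X/(mn)+1)\ll\sqrt x\log^2\cL$ to $\sN_2$. We cover the other pairs by $O(\cL^4)$ boxes $\cI\times\cJ$, where $M$ and $N$ are powers of $1+1/\cL$. In a box, the limits $X_0m/n$ and $Xm/n$ for $b$ are constant up to a factor $1+O(1/\cL)$. So a box that satisfies (i), (ii) or (iii) contributes
\[
(1+O(\cL^{-1}))\sqrt x\sum_c\ \sideset{}{^*}\sum_{m\in\cI,\,n\in\cJ}\frac1{mn}+O(\sqrt x\cL^{-3}),
\]
or at most this much if it meets the boundary of the range of $(m,n)$.

The starred pairs have density $6/\pi^2$ for $c=\pm1$ and $2/\pi^2$ for $c=\pm2$. Write $m=x^{\gamma_1}$, $n=x^{\gamma_2}$. If $(\gamma_1,\gamma_2)$ runs over a fixed polygon of area $s$, then $\sum_c\sum^*1/(mn)=(16s/\pi^2+o(1))\cL^2$. Up to $o(1)$, the polygon for $\sN_2$ is
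\[
\cR=\{0\le\gamma_1\le\gamma_2\le\gamma_1+\tfrac12,\ \gamma_1+\gamma_2\le\alpha\},
\]
whose area is $(4\alpha-1)/16$.

If $\alpha<\frac7{12}$ and $\eta$ is small, every box satisfies (iii). Hence $\sN_2\sim\pi^{-2}(4\alpha-1)\sqrt x\cL^2$. Together with Lemma \ref{lm:N1}, \eqref{eq:sandwich} and \eqref{eq:S-Sf}, this proves Theorem \ref{thm:main}. The case $\alpha=\frac12$ is part of Theorem \ref{thm:Hooley}.

If $\alpha\ge\frac7{12}$, we discard the boxes not covered by Lemma \ref{lm:box} and let $\eta\to0$. What is lost is the part of $\cR$ where $\gamma_1>\frac14$, $\gamma_2<2\gamma_1$ and $\gamma_1+\gamma_2>\frac7{12}$. Sixteen times its area is
\[
16\int_{7/12}^\alpha\Big(\frac y2-\max\Big\{\frac14,\frac y3\Big\}\Big)\,\mathrm dy=\Delta(\alpha).
\]
This gives Theorem \ref{thm:lower} for each fixed $\alpha$. Uniformity follows because $S$ and $S^\rf$ increase with $\alpha$ and the constants are continuous in $\alpha$.

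\section{Estimate for triple exponential sums}\label{sec:expsum}

\subsection{Points on a torus}
Let $V$ be the space of real binary quadratic forms, $V_\bZ$ the lattice of forms with integer coefficients, and $\bT=V/V_\bZ$. For $v\in V$ and column vectors $\bp,\bq$, put
\[
v(\bp,\bq)=v(\bp+\bq)-v(\bp)-v(\bq).
\]
We regard a primitive row vector $\lambda=(\lambda_1,\lambda_2)\in\bZ^2$ as a linear form. It vanishes at $\lambda^\vee=(\lambda_2,-\lambda_1)^{\mathrm t}$.

By a \emph{point} we mean a pair $(h,\pm\lambda)$ with $h$ a positive integer. A \emph{representative} of the point is a rational function $f=C/\lambda$, where $C$ is an integral binary cubic form with $C(\lambda^\vee)=h$. Representatives exist, and by Gauss's lemma they form one coset of $V_\bZ$. There is a unique $v(f)\in V$ such that
\begin{equation}\label{eq:v}
C=\lambda\,v(f)+E,\qquad E(\mathbf z)=h\langle\lambda^\vee,\mathbf z\rangle^3|\lambda|^{-6},
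\end{equation}
because $C-E$ vanishes at $\lambda^\vee$. We denote the class of $v(f)$ in $\bT$ by $v(h,\lambda)$. Note that $|E|\ll h|\lambda|^{-3}$. Thus any other decomposition $C=\lambda v'+E'$ with $v'\in V$ satisfies
\begin{equation}\label{eq:compare}
|v(f)-v'|\ll|E'||\lambda|^{-1}+h|\lambda|^{-4}.
\end{equation}

Here is the spacing estimate, to be proved in Section \ref{sec:spacing}.

\begin{theorem}\label{thm:spacing}
Let $H,L,Z\ge1$ satisfy $Z^3\le HL^2$ and $HZ^4\le L^4$. Take any $R$ cubes of side $1/Z$ in $\bT$. The number of points with $h\le H$ and $|\lambda|\asymp L$ such that $v(h,\lambda)$ lies in one of these cubes is
\[
\ll HL^{2+\varepsilon}(R/Z^3)^{\frac16}.
\]
\end{theorem}

Since $O(HL^2)$ cubes cover all the points, the condition $Z^3\le HL^2$ cannot be relaxed by a power of $L$.

\subsection{Three lemmas}
Put $T_a=\left(\begin{smallmatrix}a&1\\1&0\end{smallmatrix}\right)$. Let $\mathscr G$ consist of the matrices $\gamma=T_{a_k}\cdots T_{a_1}$ and $\gamma=T_{a_k}\cdots T_{a_1}T_0$ with $k\ge1$ and all $a_i\ge1$. The word is determined by $\gamma$, and we write $a(\gamma)=a_k$.

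\begin{lemma}\label{lm:Euclid}
Let $L\ge1$. The formula $(m,n)=\mu\gamma$ gives a bijection between the coprime pairs of positive integers with $\max\{m,n\}>L$ and the pairs $(\mu,\gamma)$ with $\mu$ primitive, $\gamma\in\mathscr G$ and
\[
0\le\mu_2<\mu_1\le L<a(\gamma)\mu_1+\mu_2.
\]
If $\mu_1\le L/A$ for a positive integer $A$, then each entry in the first row of $\gamma$ is at least $A$ times the entry below it.
\end{lemma}

\begin{proof}
Run the Euclidean algorithm on $(m,n)$. Take $\mu_1$ to be the first term of the sequence of remainders, starting from $\min\{m,n\}$, that is at most $L$, and take $\mu_2$ to be the next one. This gives the bijection. For the last assertion, $(a(\gamma)+1)\mu_1>L$ implies $a(\gamma)\ge A$.
\end{proof}

The frequencies of a trigonometric polynomial on $\bT$ are linear functionals $\zeta$ on $V$. For an angle $\theta$ modulo $\pi$, let $\bu=(\cos\theta,\sin\theta)^{\mathrm t}$ and $\bu'=(-\sin\theta,\cos\theta)^{\mathrm t}$, and define coordinates by
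\[
\zeta(v)=\zeta_0(\theta)v(\bu)+\zeta_1(\theta)v(\bu,\bu')+\zeta_2(\theta)v(\bu').
\]
Then $\zeta_2(\theta)$ is a linear combination of $1,\cos2\theta,\sin2\theta$ whose coefficients have norm $\asymp|\zeta|$, and its derivative is $-2\zeta_1(\theta)$. The multiples of the functionals $v\mapsto v(\bu)$ form a circular cone. We quote the decoupling theorem for this cone \cite[Theorem 1.2]{BD15} in its periodic form, which is valid for any lattice of periods.

\begin{lemma}[Bourgain--Demeter]\label{lm:dec}
Let $\Omega>0$ and $0<\rho\ll1$, and let $\theta_i$ be $\rho$-separated angles. Suppose that all frequencies of the trigonometric polynomial $F_i$ satisfy
\[
|\zeta|\asymp\Omega,\qquad\zeta_1(\theta_i)\ll\rho\Omega,\qquad\zeta_2(\theta_i)\ll\rho^2\Omega.
\]
Then $\|\sum_iF_i\|_6^2\ll\rho^{-\varepsilon}\sum_i\|F_i\|_6^2$.
\end{lemma}

We shall also use the standard sampling inequality. If $F$ has frequencies $O(\Omega)$ with $\Omega\ge1$, and $Q$ runs over a grid of cubes of side $\asymp1/\Omega$ in $\bT$, then
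\begin{equation}\label{eq:sampling}
\sum_Q\sup_Q|F|^6\ll\Omega^3\|F\|_6^6.
\end{equation}

Call a set $\cP$ of primitive vectors \emph{$J$-narrow} if $1\le|\det(\bp,\bp')|\le J$ for any two distinct members. Write $\bp^2$ for the functional $v\mapsto v(\bp)$. The next lemma is proved in Appendix \ref{app:moment}.

\begin{lemma}\label{lm:moment}
Let $J\ge1$ and let $\cP$ be $J$-narrow. The equation $j_1\bp_1^2+\dots+j_6\bp_6^2=0$ has $O(J^{6+\varepsilon})$ solutions with $\bp_i\in\cP$ and integers $|j_i|\le J$.
\end{lemma}

\subsection{Proof of Theorem \ref{thm:expsum}}
Assume $\|W\|_{C^7}=1$. Put $J=N/M$, $Y=(HMN)^{1/4}$ and $L^2=MN/Y$. The hypotheses give
\begin{equation}\label{eq:parameters}
J\le H\le Y^{\frac12},\qquad HL^2=Y^3,\qquad L^4\ge Y^5,
\end{equation}
and the bound to be proved is $HMNY^{-\frac12+\varepsilon}$.

Apply Lemma \ref{lm:Euclid}, and consider the terms with $\mu_1\sim L/(2A)$, where $A\ge1$ is a power of $2$. Let $\bp,\bq$ be the columns of $\gamma$ and put $P=AM/L$. Then
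\[
|\bp|\asymp P,\qquad|\bq|\asymp JP,\qquad JP^2=A^2Y,\qquad P\ge A,
\]
and the direction of $\bp$ lies in an arc of length $1/A$. Once $\bp$ and $\det\gamma=\pm1$ are given, $\bq$ is determined up to adding $j\bp$ with $j\ll J$. So there are $O(AY)$ matrices $\gamma$, and these terms contribute $O(HMN/A)$ trivially. We may thus assume $A\le Y^{1/2}$.

Let $f=C/\mu$ represent $(h,\mu)$. Let $C_0,C_1$ be the coefficients of $z_1^3$ and $z_1^2z_2$ in $C\circ\gamma$. This form takes the value $h\det\gamma$ at $(n,-m)^{\mathrm t}$, so that
\[
h\overline n^2\det\gamma\equiv C_0n-C_1m\pmod{m^2}.
\]
Composing \eqref{eq:v} with $\gamma$ and writing $v=v(f)$, we find
\[
C_0=mv(\bp)+O(HP^3|\mu|^{-3}),\qquad C_1=mv(\bp,\bq)+nv(\bp)+O(HJP^3|\mu|^{-3}).
\]
Therefore
\[
\frac{h\overline n^2}{m^2}\det\gamma\equiv-v(\bp,\bq)+O\Big(\frac{HYA^6}{L^4}\Big)\pmod1.
\]
By \eqref{eq:parameters} the error is $O(Y^{-1/2})$, which is acceptable.

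Next we separate $\mu$ from $\gamma$. Fix $\det\gamma$, and fix $\mu$ and $\gamma$ modulo $2$, which settles the condition $(mn,c)=1$. The condition $a(\gamma)>(L-\mu_2)/\mu_1$ is removed by completion, at the cost of a logarithm. The weight $W$ is a smooth function of the six bounded coordinates of $A\mu/L$, $\bp/P$ and $\bq/(JP)$. After a smooth truncation, it has a Fourier series in these variables whose coefficients have bounded $\ell^1$-norm. It now suffices to bound
\[
\varSigma=\sum_{h\le H}\sum_{|\mu|\asymp L/A}|F(v(h,\mu))|,\qquad F(v)=\sum_\gamma c_\gamma\,\ue(v(\bp,\bq)),
\]
where $|c_\gamma|\le1$ and $\gamma$ runs over matrices of the shape described above.

Divide the directions of $\bp$ into $O(1/(A\rho))$ arcs of length $\rho=J/P^2\le1/A$. The angle between $\bp$ and $\bq$ is $O(\rho)$, so Lemma \ref{lm:dec} applies to the corresponding parts $F_i$ of $F$. The vectors $\bp$ in one arc form an $O(J)$-narrow set. Now $\|F_i\|_6^6$ is at most the number of sextuples of matrices from this arc for which
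\[
\sum_{k\le3}v(\bp_k,\bq_k)=\sum_{k>3}v(\bp_k,\bq_k)\quad\text{for all }v.
\]
For fixed $\bp_1,\dots,\bp_6$, the difference of two solutions gives a relation $\sum j_k\bp_k^2=0$ with $j_k\ll J$. Lemma \ref{lm:moment} therefore shows that $\|F_i\|_6\ll J^{1+\varepsilon}$, and so
\[
\|F\|_6^2\ll Y^\varepsilon J^2/(A\rho)=AY^{1+\varepsilon}.
\]

Divide $\bT$ into cubes of side $\asymp1/(A^2Y)$. By \eqref{eq:sampling}, the number $R$ of cubes on which $\sup|F|\sim y$ satisfies $yR^{1/6}\ll(A^2Y)^{1/2}\|F\|_6$. By \eqref{eq:parameters}, Theorem \ref{thm:spacing} applies with $(H,L/A,Y/A)$ in place of $(H,L,Z)$. Summing over dyadic $y\ge1$, and treating the values $|F|\le1$ trivially, we conclude that
\[
\varSigma\ll Y^\varepsilon\,\frac{HL^2}{A^2}\Big(\frac{A^2Y}{Y/A}\Big)^{\frac12}(AY)^{\frac12}=HMNY^{-\frac12+\varepsilon}.
\]
This completes the proof.

\section{The spacing problem}\label{sec:spacing}

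We prove Theorem \ref{thm:spacing} by descent. From a set of points that is too concentrated we produce another such set with smaller $\lambda$, until a contradiction becomes evident.

\subsection{Configurations}
In this section $p$ is a large prime, and all points have $h\le H$ and $p\nmid h$. All size parameters are bounded by fixed powers of $p$, and $y\lessapprox z$ means $y\ll p^\varepsilon z$ for every $\varepsilon>0$. The descent has a bounded number of steps, and implied constants may change from one step to the next.

For $\ell\ge0$, write $C/\lambda\equiv C'/\lambda'\pmod{p^\ell}$ if $p^\ell$ divides the quartic form $C\lambda'-C'\lambda$. This is an equivalence relation by Gauss's lemma. Evaluating the quartic at $\lambda^\vee$, we see that it implies
\begin{equation}\label{eq:det}
p^\ell\mid\det(\lambda,\lambda').
\end{equation}
A \emph{cluster} of level $\ell$ and width $\delta$ is a set of points with representatives such that any two of them satisfy
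\[
f\equiv f'\pmod{p^\ell},\qquad|v(f)-v(f')|\ll\delta.
\]
A \emph{configuration} with parameters $(L,\ell,\delta)$ is a non-empty set $\cX$ of points with $|\lambda|\asymp L$, partitioned into $R$ such clusters. We attach to it the numbers
\[
Z=\frac{p^\ell}\delta,\qquad\cE=p_\ell R\Big(\frac{HL^2}{|\cX|}\Big)^6,
\]
where $p_0=p$ and $p_\ell=1$ for $\ell\ge1$. Note that $\cE\gg1$.

Clusters can be described on the torus. Say that two points have the same \emph{type} at level $\ell$ if they have representatives that are congruent modulo $p^\ell$. For each type $\pi$, fix a representative $f_\pi$ of one of its points. Any point of type $\pi$ has a representative $f\equiv f_\pi$, which is unique modulo $p^\ell V_\bZ$. We call $p^{-\ell}v(f)\in\bT$ the \emph{position} of the point. A cluster is then a set of points of one type whose positions lie in a cube of side $O(1/Z)$.

Both steps of the descent apply to configurations satisfying
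\begin{equation}\label{eq:hyp}
L\ge p,\qquad Z^3\ge p^{10}\cE,\qquad\delta L^4\ge p^{10}H\cE.
\end{equation}

\subsection{The $p$-adic step}
The $\nu$-jet of a rational function $F$ at a regular point $z$ will mean $(z,F(z),\dots,F^{(\nu-1)}(z))$. The following lemma adapts the argument of \cite{ESZ16,Za18}.

\begin{lemma}\label{lm:jets}
Let $1\le\nu\le4$ and $\cT\subset\bF_p^{\nu+1}$. Let $\mathcal F$ be a non-empty set of rational functions over $\bF_p$ of degree at most $4$. Suppose that each $F\in\mathcal F$ has at least $k$ of its $\nu$-jets in $\cT$, and that each element of $\cT$ is a $\nu$-jet of two distinct members of $\mathcal F$. Then $|\cT|\gg k^{\nu+1}$.
\end{lemma}

\begin{proof}
We may assume that $k$ is large. Note that $k\le p$. Let $\Psi(z,y_0,\dots,y_{\nu-1})$ be a non-zero polynomial of least degree $d$ that vanishes on $\cT$. Then $d\ll|\cT|^{1/(\nu+1)}$, so it suffices to show that $d\gg k$.

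Suppose that $d/k$ is small. For $F\in\mathcal F$, the function $\Psi(z,F,\dots,F^{(\nu-1)})$ has degree $O(d)$ and at least $k$ zeros, so it vanishes identically. In particular $\Psi$ involves some $y_i$. Take $i$ maximal. Let $F\ne F_1$ share a jet in $\cT$ at $z_0$. Then $F-F_1$ vanishes at $z_0$ to an order $s$ with $\nu\le s\le8$, and its $j$-th derivative has order exactly $s-j\ge1$ for $j\le i$. Expand
\[
0=\Psi(z,F,\dots,F^{(i)})-\Psi(z,F_1,\dots,F_1^{(i)})
\]
in powers of $z-z_0$. The coefficient of $(z-z_0)^{s-i}$ is a non-zero multiple of the value of $\partial\Psi/\partial y_i$ at the common jet. Hence $\partial\Psi/\partial y_i$ vanishes on $\cT$. It is not the zero polynomial, because $d<p$. This contradicts the minimality of $d$.
\end{proof}

\begin{lemma}\label{lm:padic}
Given a configuration satisfying \eqref{eq:hyp}, there are $\nu\in\{0,\dots,4\}$, $T\ge1$ and a configuration with
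\[
L'=\frac L{\sqrt p\,T},\qquad\delta'=p^2T^2\delta,\qquad Z'=\frac{p^{1-\nu}}{T^2}Z,\qquad\cE'\lessapprox\frac{\cE}{p^{\max\{\nu,1\}}T^6}.
\]
\end{lemma}

\begin{proof}
\emph{Step 1: factorization.} Each $\lambda$ lies in exactly one of the $p+1$ sublattices of index $p$ in $\bZ^2$. Fix a reduced basis $\mathbf b_1,\mathbf b_2$ of determinant $p$ for each sublattice, and write $\lambda=r_1\mathbf b_1+r_2\mathbf b_2$. Here $r_2\ne0$, since $\lambda$ is primitive and $|\lambda|\gg p$. There are powers of two $A,B\ge1$ such that
\[
|\mathbf b_1|\asymp\frac{\sqrt p}A,\qquad|\mathbf b_2|\asymp\sqrt pA,\qquad r_1\ll\frac{LA}{\sqrt p},\qquad|r_2|\asymp\frac L{\sqrt pAB}.
\]
We fix $A$ and $B$ by the pigeonhole principle and put $T=AB$. Let $j=[r_1/r_2]\ll A^2B$, and let $g$ be the matrix with rows $\mathbf b_1$ and $\mathbf b_2+j\mathbf b_1$. Then
\[
\lambda=\mu g,\qquad\det g=p,\qquad|g|\ll\sqrt p\,T,
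\]
where $\mu$ is primitive and $|\mu|\asymp L'$. We call $(h,\pm\mu)$ the \emph{parent} of $(h,\pm\lambda)$.

At the cost of a factor $O(B)$ in the number of points, we also fix $[j/A^2]$. After multiplication on the left by one fixed element of $\mathrm{SL}_2(\bZ)$, the columns of every $g$ then lie in one symmetric rectangle of area $O(p)$. If such a rectangle contains a basis of a lattice of covolume $p$, it contains only $O(1)$ points of that lattice. So only $O(1)$ of our matrices have a given column lattice. Losing a constant factor, we may assume that distinct matrices $g$ have distinct column lattices. Label the column lattice of $g$ by $z_g\in\bF_p$ if it contains $(z_g,1)^{\mathrm t}$, and by $z_g=\infty$ otherwise.

Finally, we keep only the points whose parent has $\asymp k$ children among the remaining points, for a suitable $k$ with $1\le k\ll p$. We are left with a set $\cX_1$ of $\gtrapprox|\cX|/B$ points. Since $|\cX_1|\ll pHL'^2$, we have
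\[
T\le T^2/B\lessapprox HL^2/|\cX|\le\cE^{1/6}.
\]
By \eqref{eq:hyp}, it follows that
\begin{equation}\label{eq:room}
H/L'^4\le\delta',\qquad p^{-3}T^{-2}Z\ge p^{1/4}.
\end{equation}
Split each cluster of $\cX_1$ according to $g$. If $\ell\ge1$, then \eqref{eq:det} shows that a cluster involves only one sublattice. In all cases we get $O(p_\ell A^2R)$ \emph{pieces}.

\emph{Step 2: the parents of a piece.} Let $g^*=pg^{-1}$. Then $\lambda g^*=p\mu$ and $\lambda^\vee=g^*\mu^\vee$. Hence if $f=C/\lambda$ represents a point, then $\widetilde f=(C\circ g^*)/\mu$ represents its parent, and
\begin{equation}\label{eq:Hecke}
\widetilde f=p\,f\circ g^*,\qquad\widetilde f\circ g=p^3f.
\end{equation}
By \eqref{eq:compare} and \eqref{eq:room}, $v(\widetilde f)=p\,v(f)\circ g^*+O(\delta')$. The quartic attached to $\widetilde f-\widetilde f'$ is $p^{-1}(C\lambda'-C'\lambda)\circ g^*$. So the parents of a piece form a cluster of width $\delta'$ and level $\max\{0,\ell-1\}$.

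For each piece, let $\ell'\le\ell+3$ be the largest integer such that one congruence class modulo $p^{\ell'}$ contains a proportion at least $2^{\ell-1-\ell'}$ of the functions $\widetilde f$. Replace the piece by that class. Losing a constant factor, we may assume that $\ell'$ is the same for all pieces. Put
\[
\nu=\ell+3-\ell'\in\{0,\dots,4\}.
\]
Then $Z'=p^{\ell'}/\delta'$ has the stated value, and $Z'\ge p^{1/4}$ by \eqref{eq:room}. If $\nu\ge1$, the maximality of $\ell'$ shows that each class modulo $p^{\ell'+1}$ contains less than half of the reduced piece. We can then arrange at least half of its members in disjoint pairs with $\widetilde f\not\equiv\widetilde f'\pmod{p^{\ell'+1}}$.

For each type at level $\ell'$, divide a copy of $\bT$ into cubes $Q$ of side $\asymp1/Z'$. Assign each piece to a cube containing the position of one of its parents. For each cube used, fix a representative $f_Q=C_Q/\mu_Q$ of a point in it. Add a common element of $V_\bZ$ to the functions $\widetilde f$ of each piece so that
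\[
\widetilde f\equiv f_Q\pmod{p^{\ell'}},\qquad|v(\widetilde f)-v(f_Q)|\ll\delta'.
\]
Since $Z'$ is large, these conditions determine $\widetilde f$ in terms of the parent and of $Q$. The pair (parent, $Q$) thus defines a rational function over $\bF_p$ of degree at most $4$, namely
\[
F(z)=p^{-\ell'}(\widetilde f-f_Q)(z,1)\bmod p.
\]
The two members of one of our pairs give distinct functions $F$.

Suppose that $\nu\ge1$, $z_g\ne\infty$ and $\mu_Q(z_g,1)\ne0$ in $\bF_p$. We claim that all functions $F$ coming from one piece have the same $\nu$-jet at $z_g$. They are regular there, since the primitivity of $\mu g$ gives $\mu(z_g,1)\neq0$. Write $\widetilde f-\widetilde f'=p^{\ell'}G/(\mu\mu')$. By \eqref{eq:Hecke}, the form $G\circ g$ is divisible by $p^\nu$. The column lattice of $g$ has the basis $(z_g,1)^{\mathrm t}$, $(p,0)^{\mathrm t}$, so the polynomial $G(z_g+py,1)$ in $y$ is divisible by $p^\nu$. Hence $G(z,1)$ modulo $p$ vanishes at $z_g$ to order at least $\nu$, as claimed.

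\emph{Step 3: counting the cubes.} Form a graph whose vertices are the pairs (parent, $Q$) that occur. If $\nu\ge1$, each pair of points chosen in Step 2 gives an edge between their parents. If $\nu=0$, each point gives a loop at its parent. A parent occurs with $O(1)$ cubes. So there are $O(|\cX_1|/k)$ vertices and $\gg|\cX_1|$ edges, and all degrees are $O(k)$. The edges at a vertex have distinct labels $z_g$.

Repeatedly delete vertices whose degree is less than a small constant times $k$. At least half of the edges survive. Hence the set $\cX'$ of surviving parents satisfies
\[
|\cX'|\gg|\cX_1|/k\gtrapprox|\cX|/(Bk).
\]
We claim that each surviving cube $Q$ has $\gg k^{\nu+1}$ pieces assigned to it. This is trivial for bounded $k$. For $\nu=0$ it holds because the loops at a vertex come from distinct pieces. Otherwise, discard the edges whose label is $\infty$ or a zero of $\mu_Q(z,1)$, which lowers each degree by at most $2$. Let $\cT$ be the set of common jets along the remaining edges in $Q$. Lemma \ref{lm:jets} gives $|\cT|\gg k^{\nu+1}$, and each piece supplies at most one jet. The claim follows.

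Thus $\cX'$ splits into $R'\ll p_\ell A^2Rk^{-\nu-1}$ clusters of level $\ell'$ and width $\delta'$. Using $k\ll p$, we obtain
\[
\frac{\cE'}{\cE}\lessapprox p_{\ell'}A^2k^{-\nu-1}\Big(\frac{Bk}{pT^2}\Big)^6\ll p_{\ell'}\,p^{-\nu-1}T^{-6}.
\]
Since $\ell'=0$ implies $\nu\ge3$, the lemma is proved.
\end{proof}

\subsection{The real step}

\begin{lemma}\label{lm:real}
Given a configuration satisfying \eqref{eq:hyp}, there are $A\ge1$, a number $S$ with $p^{-1/2}\le S\ll pA^2$, and a configuration of the same level with
\[
L'=\frac L{\sqrt pA},\qquad\delta'=\frac\delta S,\qquad\cE'\lessapprox\frac S{pA^5}\,\cE.
\]
\end{lemma}

\begin{proof}
Apply Lemma \ref{lm:Euclid} to $(|\lambda_1|,|\lambda_2|)$ with $L/\sqrt p$ in place of $L$, and adjust signs. For some $A\ge1$ and for $\gtrapprox|\cX|$ of the points, we get $\lambda=\mu\gamma$ with $|\mu|\asymp L'$ and $\gamma\in\Gamma$. Here $\Gamma$ is the set of $\gamma\in\mathrm{SL}_2(\bZ)$ with $|\gamma|^2\asymp Y:=pA^2$ and with second row $O(|\gamma|/A)$.

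Let $\theta_\gamma$ be the direction of the major axis of the image of the unit disc under $\gamma$. These directions lie in an arc of length $O(1/A)$. If $|\theta_\gamma-\theta_{\gamma'}|\le1/Y$, then $\gamma^{-1}\gamma'$ is bounded. So an arc of length $\rho\gg1/Y$ contains $\theta_\gamma$ for $O(\rho Y)$ matrices. In particular $|\Gamma|\ll Y/A$, whence $|\cX|\lessapprox HL^2/A$ and $A^6\lessapprox\cE$.

If $f$ represents $(h,\mu)$, then $f\circ\gamma$ represents $(h,\lambda)$. By \eqref{eq:compare} and \eqref{eq:hyp},
\[
|v(f\circ\gamma)-v(f)\circ\gamma|\ll HY^3/L^4\le\delta.
\]
The matrix $\gamma$ permutes the types. If $(h,\mu)$ has type $\pi$ and position $w$, then $(h,\lambda)$ has type $\pi\gamma$ and position $w\circ\gamma+c_{\pi,\gamma}+O(1/Z)$, where $c_{\pi,\gamma}$ depends only on $\pi$ and $\gamma$.

By summing Fej\'er kernels, we construct trigonometric polynomials $\phi_\pi$ with frequencies $O(Z)$ such that
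\[
0\le\phi_\pi\ll1,\qquad\sum_\pi\|\phi_\pi\|_2^2\ll RZ^{-3},
\]
and such that $\phi_\pi\ge1$ within a large constant times $1/Z$ of the position of any point of $\cX$ of type $\pi$. Put $\phi_{\pi,\gamma}(w)=\phi_{\pi\gamma}(w\circ\gamma+c_{\pi,\gamma})$ and $\Phi_\pi=\sum_{\gamma\in\Gamma}\phi_{\pi,\gamma}$. Then
\begin{equation}\label{eq:dual}
|\cX|\lessapprox\sum_{(h,\mu),\ |\mu|\asymp L'}\Phi_\pi(w),
\end{equation}
where $\pi$ and $w$ are the type and position of $(h,\mu)$. The frequencies of $\phi_{\pi,\gamma}$ satisfy
\[
\zeta_0(\theta_\gamma)\ll YZ,\qquad\zeta_1(\theta_\gamma)\ll Z,\qquad\zeta_2(\theta_\gamma)\ll Z/Y.
\]

Use a smooth dyadic partition to write $\Phi_\pi=\sum_S\Phi_{\pi,S}$ with $p^{-1/2}\le S\ll Y$. The frequencies of $\Phi_{\pi,S}$ have $|\zeta|\asymp SZ$, except that for $S=p^{-1/2}$ we only require $|\zeta|\ll SZ$. All the cutoffs we use are convolutions with measures of bounded mass, so they are bounded on $L^2$ and $L^\infty$. We claim that
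\begin{equation}\label{eq:PhiS}
\|\Phi_{\pi,S}\|_6^6\lessapprox\frac{Y^4}{A^2S^2}\sum_{\gamma\in\Gamma}\|\phi_{\pi,\gamma}\|_2^2.
\end{equation}
For $S=p^{-1/2}$ this follows from H\"older's inequality, since $|\Gamma|^5\ll pY^4/A^2$.

For larger $S$, decompose the term indexed by $\gamma$ further into smooth dyadic parts on which $|\zeta_1(\theta_\gamma)|\asymp\rho SZ$. Here
\[
(SY)^{-\frac12}\le\rho\ll\min\{1,1/S\},
\]
and for $\rho=(SY)^{-1/2}$ we only require $\zeta_1(\theta_\gamma)\ll\rho SZ$. Note that $\zeta_2(\theta_\gamma)\ll\rho^2SZ$ in all cases. Fix $\rho$. A given frequency $\zeta$ can occur only when $\theta_\gamma$ lies in one of $O(1)$ arcs of length $O(1/(\rho SY))$. For the smallest $\rho$, this holds because $\zeta_2(\theta)\ll\rho^2|\zeta|$ confines $\theta$ to $O(1)$ arcs of length $O(\rho)$. For the other $\rho$, it holds because $\zeta_2\ll Z/Y$ while its derivative has size $\asymp\rho SZ$. So each frequency occurs for $O(1/(\rho S))$ matrices.

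Group the matrices according to $I\ll1+1/(A\rho)$ arcs of length $\rho$, each containing $\theta_\gamma$ for $O(I_1)$ matrices, where $I_1=Y\min\{\rho,1/A\}$. The sum over one group has sup-norm $O(I_1)$. By the bounded overlap just shown, the square of its $L^2$-norm is $\ll(\rho S)^{-1}\sum\|\phi_{\pi,\gamma}\|_2^2$, summed over the group. Lemma \ref{lm:dec} and H\"older's inequality now bound the sixth moment of the part indexed by $\rho$ by
\[
\lessapprox\frac{I^2I_1^4}{\rho S}\sum_{\gamma\in\Gamma}\|\phi_{\pi,\gamma}\|_2^2.
\]
Since $II_1\ll Y/A$, $I_1\le\rho Y$ and $\rho\ll1/S$, this proves \eqref{eq:PhiS}.

Summing \eqref{eq:PhiS} over the types gives $\sum_\pi\|\Phi_{\pi,S}\|_6^6\lessapprox Y^5A^{-3}S^{-2}RZ^{-3}$. Choose $S$ so that \eqref{eq:dual} holds with $|\Phi_{\pi,S}|$ in place of $\Phi_\pi$. For each type, divide a copy of $\bT$ into cubes of side $\asymp1/(SZ)$. Losing a logarithm, we may restrict \eqref{eq:dual} to the set $\cX'$ of points $(h,\pm\mu)$ lying in $R'$ cubes that contain equally many points up to a factor $2$. H\"older's inequality and \eqref{eq:sampling} give
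\[
|\cX|^6\lessapprox\frac{|\cX'|^6}{R'}(SZ)^3\sum_\pi\|\Phi_{\pi,S}\|_6^6\lessapprox\frac{|\cX'|^6}{R'}\cdot\frac{SY^5R}{A^3}.
\]
As $L'^2=L^2/Y$, this says that $\cE'\lessapprox S\cE/(YA^3)$.
\end{proof}

\subsection{Concluding Theorem \ref{thm:spacing}}
Fix a small $\eta>0$. Suppose that $L$ is large and that more than $HL^{2+\eta}(R/Z^3)^{1/6}$ points fall in the $R$ cubes. Each $h\le H\le L^4$ has $O(1/\eta)$ prime factors $p\sim L^{\eta/20}$. So there is a prime $p\sim L^{\eta/20}$ such that $p\nmid h$ for at least half of the points. These points form a configuration of level $0$ and width $1/Z$ with $\cE\le p^{-100}Z^3$.

For any configuration, put
\[
\cA=\frac{Z^3}\cE,\qquad\cB=\frac{HL^2}\cE,\qquad\cC=\frac{\delta L^4}{H\cE},\qquad\cW=\frac{L^2Z}\cE.
\]
Since $\delta\ge1/Z$, we have
\begin{equation}\label{eq:relations}
\cA\cB^2=H^2\cW^3/L^2,\qquad\cA\cC\ge\cW^2/H.
\end{equation}
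For the initial configuration, the two hypotheses of the theorem give $\cB\ge\cA\ge p^{100}$ and $\cW^2/H\ge\cA^2$. In particular $\cC\ge p^{100}$.

As long as $L\ge p$, we proceed as follows. If $\cA\ge p^{20}$, we apply Lemma \ref{lm:padic}. Otherwise we apply Lemma \ref{lm:real}, and then multiply the new width by
\[
K=\max\{1,S^2/(p^2A)\}\ll A^3,
\]
keeping the same clusters. Up to a loss of $p^\varepsilon$, the four quantities are multiplied by at least the following factors:
\[
\begin{array}{c|cccc}
&\cA&\cB&\cC&\cW\\\hline
\rule{0pt}{13pt}\text{Lemma \ref{lm:padic}}&p^{-5}&1&1&1\\[2mm]
\text{Lemma \ref{lm:real}}&\dfrac{pS^2A^5}{K^3}\gg1&\dfrac{A^3}S\gg p^{-1}&\dfrac{KA}{pS^2}\ge p^{-3}&\dfrac{A^3}K\gg1
\end{array}
\]
Each step divides $L$ by at least $\sqrt p$. So there are $O(1/\eta)$ steps, and the losses accumulate only to $p^\varepsilon$.

Apart from these losses, $\cW$ never decreases. By \eqref{eq:relations}, we therefore have $\cA\cB^2\gtrapprox p^{300}$ and $\cA\cC\gtrapprox p^{200}$ throughout. Lemma \ref{lm:real} is used only when $\cA<p^{20}$, and at such times $\cB\gtrapprox p^{140}$ and $\cC\gtrapprox p^{180}$. It follows by induction that every configuration in the sequence satisfies
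\begin{equation}\label{eq:invariant}
\cA\gtrapprox p^{15},\qquad\cB\gtrapprox p^{100},\qquad\cC\gtrapprox p^{100}.
\end{equation}
In particular \eqref{eq:hyp} holds whenever it is needed.

We end with a configuration in which $L<p$. As $\cE\gg1$, \eqref{eq:invariant} gives $\delta>H$ and $Z>1$, so that $p^\ell>H$. Two points of a cluster with the same $\lambda$ have $C\equiv C'$ modulo $p^\ell$, hence $h\equiv h'$, and so they coincide. Each cluster thus has $O(p^2)$ points. It follows that $R\gg|\cX|/p^2$ and $\cE\gg HL^2/p^2$. This means $\cB\ll p^2$, contrary to \eqref{eq:invariant}. Theorem \ref{thm:spacing} is proved.

\appendix

\section{Mean values of arithmetic functions}\label{app:mean}

The function $\varrho(y,m)$ is multiplicative in $m$. For odd $m$ coprime to $y$ it equals $\sum_{d\mid m}\mu^2(d)(\frac yd)$, where $\mu$ now denotes the M\"obius function. It vanishes if $(y,m)>1$. We have $\varrho(y,2)=2$ if $y\equiv1\pmod4$, and $\varrho(y,2^k)=4$ if $k\ge2$ and $y\equiv1\pmod8$. In the other cases these two values are $0$.

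\begin{lemma}\label{lm:average}
For $M,B\ge1$ and $c\in\{\pm1,\pm2\}$,
\[
\sum_{\substack{m\le M\\(m,c)=1}}\Big(\sum_{b\le B}\varrho(-cb,m)-B\frac{\varphi(m)}m\Big)\ll MB^{\frac34}\log^5(2MB).
\]
\end{lemma}

\begin{proof}
Write $m=2^km_1$ with $m_1$ odd, and expand $\varrho(-cb,m_1)$ as a sum over $d\mid m_1$. For $d\le B$, sum over $b$ in classes modulo $8$, and remove the condition $(b,m_1)=1$ by M\"obius inversion. The term $d=1$ gives $B\varphi(m)/m+O(\tau(m))$. By the P\'olya--Vinogradov inequality, the terms $1<d\le B$ give $O(\tau(m)^2B^{1/2}\log2B)$. These errors are acceptable.

For $d>B$, write $m=2^kdl$ and fix $k,l,b$. What remains is the sum of $\mu^2(d)(\frac{-4cb}d)$ over $B<d\le M_1:=M/(2^kl)$. If $-cb\ne\square$ and $M_1>B$, the same inequality bounds it by
\[
\ll\sum_{r\ge1}\min\{M_1/r^2,B^{\frac12}\log2B\}\ll M_1^{\frac12}B^{\frac14}\log2B\le M_1B^{-\frac14}\log2B.
\]
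For the $O(B^{1/2})$ values of $b$ with $-cb=\square$, we use the trivial bound $M_1$. Summing over $k,l,b$ completes the proof.
\end{proof}

Let $\psi(f)=\prod_{p\mid f}\psi(p)$, where $\psi(2)=\frac14$ and $\psi(p)=\frac{p-1}{p+1}$ for $p\ge3$.

\begin{lemma}
For $M\ge2$ and any integer $y$ that is not a square,
\begin{equation}\label{eq:nonsquare}
\sum_{m\le M}\frac{\varrho(y,m)}m\ll\log(2|y|)\log M.
\end{equation}
For fixed $f\ge1$ and $M\to+\infty$,
\begin{equation}\label{eq:square}
\sum_{m\le M}\frac{\varrho(f^2,m)}m\sim\frac4{\pi^2}\psi(f)\log^2M.
\end{equation}
\end{lemma}

\begin{proof}
The character $\chi=(\frac{4y}{\cdot})$ is non-principal, and $\varrho(y,m)\le4\sum_{d\mid m}\chi(d)$. All partial sums of $\sum\chi(d)/d$ are $O(\log2|y|)$, which gives \eqref{eq:nonsquare}.

The series $\sum\varrho(f^2,m)m^{-s}$ has local factor $1$ at $p\mid f$. At the other primes, its local factor takes the value $1/\psi(p)$ at $s=1$. The series is therefore the square of the Riemann zeta function times an Euler product that converges absolutely for $\Re s>\frac12$ and equals $8\psi(f)/\pi^2$ at $s=1$. This gives \eqref{eq:square}.
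\end{proof}

\section{Estimate for a sixth moment}\label{app:moment}

We prove Lemma \ref{lm:moment}. Let $\cP$ be $J$-narrow with $|\cP|\ge2$. Express its members in terms of a pair with the largest determinant. The coefficients are at most $1$ in absolute value. So, after a change of coordinates in $\mathrm{SL}_2(\bR)$, all members satisfy $J^{-1/2}\ll|\bp|\ll J^{1/2}$. Their directions are then $\gg1/J$ apart, whence $|\cP|\ll J$.

Let $\sigma$ be the infimum of the exponents $s\ge0$ for which the number of solutions in the lemma is $O(J^{6+s})$, uniformly in $\cP$. It is finite, and we must show that $\sigma=0$. Put
\[
r_K(v)=|\{\bp\in\cP:\|v(\bp)\|\le1/K\}|.
\]
The function $\max\{0,1-2J\|y\|\}$ has non-negative Fourier coefficients, which are $\gg1/J$ at the frequencies $|j|\le J$. Hence the number of solutions is $\ll J^6\int_\bT r_J^6$. For dyadic $R$ with $J^\varepsilon\le R\ll J$, let $E_R$ be the set where $r_J\sim R$. Put $K=C_1J/R$, where $C_1$ is a large constant. For large $J$ we have $1\le K\le J/10$.

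We first compare $r_J$ with $r_K$. Any three of the functionals $\bp^2$ are linearly independent. Say that a triple $\bp_1,\bp_2,\bp_3$ \emph{controls} $\bp$ if $\bp^2=\sum c_i\bp_i^2$ with all $|c_i|\le1$. Among any four vectors, a triple with the largest $|\det(\bp_1^2,\bp_2^2,\bp_3^2)|$ controls the fourth, by Cramer's rule. So for $v\in E_R$, the vectors counted by $r_J(v)$ include $\gg R^3$ triples each of which controls at least $c_0R$ of them. Here $c_0>0$ is absolute.

Fix a triple. The set where $\|v(\bp_i)\|\le1/(10K)$ for $i=1,2,3$ is a disjoint union of parallelepipeds in $\bT$. In each of them, the conditions $\|v(\bp_i)\|\le1/J$ cut out a proportion $(10K/J)^3$ of the volume. Suppose that this small part contains some $v$ for which the triple controls $c_0R$ vectors $\bp$ counted by $r_J(v)$. For those $\bp$ and every $v'$ in the parallelepiped, we have
\[
\|v'(\bp)\|\le\frac1J+\frac6{10K}\le\frac1K.
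\]
So $r_K\ge c_0R$ on the whole parallelepiped. Summing over the triples, we get
\begin{equation}\label{eq:dilate}
R^3\operatorname{vol}(E_R)\ll\Big(\frac KJ\Big)^3\int_{r_K\ge c_0R}r_K^3.
\end{equation}

A Fej\'er kernel gives $r_K\ll J/K+|\Phi|$, where
\[
\Phi(v)=\frac1K\sum_{\bp\in\cP}\sum_{0<|j|\le K}a_j\,\ue(jv(\bp)),\qquad|a_j|\le1.
\]
If $C_1$ is large enough, then $r_K\ll|\Phi|$ on the domain of integration in \eqref{eq:dilate}. Hence $\operatorname{vol}(E_R)\ll R^{-9}\|\Phi\|_6^6$.

Split $\Phi$ into dyadic parts $|j|\sim K_1$, $|\bp|\sim P$, using the coordinates chosen at the start. Divide the directions into arcs of length $\rho=\min\{1,K_1/P^2\}$. There are $O(J/K_1)$ arcs, and the vectors in each arc form an $O(K_1)$-narrow set. By Lemma \ref{lm:dec} and the definition of $\sigma$, the sixth moment of such a part is at most
\[
J^{o(1)}K^{-6}(J/K_1)^3K_1^{6+\sigma}\le J^{o(1)}R^3K^\sigma.
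\]
Therefore $R^6\operatorname{vol}(E_R)\le J^{(1-\varepsilon)\sigma+o(1)}$. The set where $r_J\le2J^\varepsilon$ contributes $O(J^{6\varepsilon})$ to $\int r_J^6$. We conclude that $\sigma\le\max\{6\varepsilon,(1-\varepsilon)\sigma\}$ for every small $\varepsilon>0$, and so $\sigma=0$. \qed

\end{document}
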